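\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{claim}[prop]{Claim}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{qst}[prop]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\numberwithin{equation}{section}
\def\NN{\mathbb N}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\TT{\mathbb T}\def\bA{\mathbb A}
\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cM{\mathcal M}\def\cP{\mathcal P}\def\cZ{\mathcal Z}
\def\sH{\mathsf H}\def\sh{\mathsf h}\def\hx{\hat x}\def\e{\varepsilon}

\title[Global rigidity of commuting endomorphisms]{Global rigidity for commuting non-invertible local diffeomorphisms of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
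Let $f_1,\dots,f_k$ be commuting $C^\infty$ local diffeomorphisms of $\TT^d$ whose linearizations have no rank-one factor and no invertible factor. We prove that they are simultaneously $C^\infty$-conjugate to affine maps. Both assumptions concern only the homotopy classes. No map is required to be expanding, Anosov or partially hyperbolic, and no semi-conjugacy or invariant measure is given.

As applications, we obtain a centralizer dichotomy for every local diffeomorphism with irreducible non-invertible linearization, and a criterion for a diffeomorphism to be smoothly conjugate to an ergodic automorphism.
\end{abstract}
\maketitle

\section{Introduction}

Anosov diffeomorphisms and expanding maps of tori are topologically conjugate to their linearizations \cite{Sh,F,Ma}. Part of this theory needs no hyperbolicity. A diffeomorphism homotopic to an Anosov automorphism, or a map homotopic to an expanding one, is always semi-conjugate to its linearization. Franks \cite{F} asked whether this remains true for a hyperbolic linearization which is neither invertible nor expanding.

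It does not, and a semi-conjugacy, when there is one, tends to be rigid. An, Gan, Gu and Shi \cite{AGGS} treated irreducible non-invertible Anosov maps with one-dimensional stable bundle, and showed that a conjugacy to the linearization is smooth along stable leaves. On $\TT^2$, Gu and Xia \cite{GX} proved that a non-invertible map with an unstable cone-field which is semi-conjugate to its non-expanding hyperbolic linearization must be Anosov, and that the semi-conjugacy is then a conjugacy. See \cite{GX2} for nonlinear targets. All these results assume an invariant cone-field.

A second source of rigidity is commutation. The global rigidity conjecture of Katok and Spatzier predicts that irreducible higher-rank abelian Anosov actions are algebraic. On tori and nilmanifolds it was proved by Rodriguez Hertz and Wang \cite{RHW}, after Fisher, Kalinin and Spatzier \cite{FKS}. Spatzier and Yang \cite{SY} proved the analogue for semigroups containing an expanding map. In each case a uniformly hyperbolic element supplies a topological conjugacy at the outset.

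\begin{qst}
Can non-invertibility take the place of hyperbolicity altogether? That is, does the homotopy class of a non-invertible higher-rank action force the semi-conjugacy to exist, to be injective and to be smooth?
\end{qst}

We answer this question affirmatively on tori of every dimension.

\subsection{Rigidity from homotopy data}

Let $f_1,\dots,f_k$ be commuting local diffeomorphisms of $\TT^d$ with linearizations $A_1,\dots,A_k$. Put
\[
f=f_1\circ\dots\circ f_k,\qquad A=A_1\cdots A_k,\qquad A^a=A_1^{a_1}\cdots A_k^{a_k}\quad(a\in\ZZ^k).
\]
Triangularizing the $A_i$ simultaneously gives the \emph{joint eigenvalues}, which are homomorphisms $\lambda:\ZZ^k\to\overline\QQ^{\,\times}$. We say that the linearization
\begin{itemize}
\item is \emph{totally non-invertible} if no eigenvalue of $A$ is an algebraic unit, or equivalently, if there is no non-trivial quotient torus on which every $A_i$ acts as an automorphism;
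\item has \emph{no rank-one factor} if every group $\lambda(\ZZ^k)$ has rank at least two.
\end{itemize}

\begin{maintheorem}\label{A}
Let $f_1,\dots,f_k$ be commuting $C^\infty$ local diffeomorphisms of $\TT^d$ whose linearization is totally non-invertible and has no rank-one factor. Then there is a $C^\infty$ diffeomorphism $h$, homotopic to the identity, such that every $h\circ f_i\circ h^{-1}$ is affine.
\end{maintheorem}

\begin{rmk}
The matrices may be reducible and may have Jordan blocks. The action need not contain any map homotopic to an expanding one, so even the existence of a semi-conjugacy on $\TT^d$ is part of the conclusion. If the action contains an expanding map, Theorem \ref{A} is the case of \cite{SY} for the standard torus. The rank assumption cannot be dropped, as products with a nonlinear expanding circle map show.
\end{rmk}

\subsection{Applications to centralizers}

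\begin{maincor}\label{B}
Let $f$ be any $C^\infty$ local diffeomorphism of $\TT^d$ whose linearization $A$ is irreducible over $\QQ$, with $|\det A|\geqslant2$. If $f$ is not $C^\infty$-conjugate to $A$, then the linearization $B$ of every $C^\infty$ local diffeomorphism commuting with $f$ satisfies $B^n=A^m$ for some $n\geqslant1$ and $m\geqslant0$.
\end{maincor}

On $\TT^2$ this applies to every $C^\infty$ local diffeomorphism in the homotopy classes studied in \cite{GX}. The next statement applies in particular to diffeomorphisms derived from Anosov.

\begin{maincor}\label{C}
Let $g$ be any $C^\infty$ diffeomorphism of $\TT^d$ homotopic to an ergodic automorphism $B$. Then $g$ is $C^\infty$-conjugate to $B$ if and only if it commutes with a $C^\infty$ local diffeomorphism homotopic to $x\mapsto2x$.
\end{maincor}

\subsection{Comparison with actions by diffeomorphisms}

For $\ZZ^k$-actions by diffeomorphisms, Kalinin and Katok \cite{KK} derived an absolutely continuous invariant measure from Cartan homotopy data. Katok and Rodriguez Hertz \cite{KRH} extended this to strongly simple data. Their conclusions hold almost everywhere, whereas Theorem \ref{A} is global. The proof has three steps.
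\begin{enumerate}
\item As in \cite{KK}, we lift Haar measure and work near the walls of Weyl chambers. We look for a transitive group of symmetries of a coarse Lyapunov leaf, an idea going back to Katok and Spatzier \cite{KSp}. We do not know the dimension of the leaves, so we obtain the group from an entropy argument. Without it, the leaves would carry marked points which locate a linear coordinate at too small a cost.
\item We deduce that the semi-conjugacy of inverse limits is a diffeomorphism along typical stable and unstable manifolds, and that it descends to the support of the measure in $\TT^d$.
\item We make the estimates along leaves uniform. This is where non-invertibility is essential. As in \cite{AGGS,GX}, the tool is the density of preimages. We use it to choose backward orbits along which a composition inequality of Moser \cite{Mo} becomes a contraction.
\end{enumerate}

\medskip\noindent\textbf{Organization of this paper.}
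Section \ref{s2} sets up the inverse limit and the results quoted from Pesin theory. Sections \ref{s3}, \ref{s4} and \ref{s5} carry out the three steps, and Theorem \ref{A} is proved at the end of Section \ref{s5}. The corollaries are proved in Section \ref{s6}.

\section{Preliminaries}\label{s2}

We keep the assumptions of Theorem \ref{A} until the end of Section \ref{s5}.

\subsection{The semi-conjugacy on the inverse limit}

An algebraic integer of modulus one is a unit, so $A$ is hyperbolic. Write $\RR^d=E^s\oplus E^u$. The group $G=\bigcup_nA^{-n}\ZZ^d$ is dense in $\RR^d$, because the transpose of $A$ acts invertibly on its annihilator, which is therefore trivial.

We first reduce to commuting lifts. Fix a lift $F$ of $f$. For $a\in\NN^k$, a lift $F'$ of $f^a=\prod f_i^{a_i}$ satisfies $F'F=FF'+m$ with $m\in\ZZ^d$. The class $m(a)$ of $m$ in the finite group $\ZZ^d/(I-A)\ZZ^d$ does not depend on the lift. It vanishes exactly when $f^a$ has a lift commuting with $F$, and such a lift is unique. The maps $v\mapsto A^av+m(a)$ define an action of $\NN^k$ by permutations of this finite group. Hence for some $N$ every $f_i^N$ has a lift commuting with $F$. By uniqueness these lifts commute with each other.

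It suffices to linearize the $f_i^N$. Indeed, let a continuous map commute with $A^N$, and write its lift as a linear map plus a periodic function $u$. Every difference $u(x)-u(y)$ has a bounded two-sided $A^N$-orbit, so it is zero and the map is affine.

We therefore assume that the $f_i$ have commuting lifts. They generate diffeomorphisms $F^a$ of $\RR^d$, for $a\in\ZZ^k$. Put $\mathbf1=(1,\dots,1)$ and $F=F^{\mathbf1}$.

There is a unique continuous $H_0:\RR^d\to\RR^d$ at bounded distance from the identity with $H_0F=AH_0$, and it is onto \cite[Theorem 8.2.1]{AH}. The geometric series defining $H_0$ shows that it is uniformly H\"older at small scales. Uniqueness gives $H_0F^a=A^aH_0$. As observed in \cite{AGGS},
\begin{equation}\label{approx}
|H_0(x+m)-H_0(x)-m|\leqslant C\|A^n|_{E^s}\|\qquad(m\in A^n\ZZ^d).
\end{equation}
Indeed, this vector has a bounded forward orbit and is the image under $A^n$ of a bounded vector.

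Let $\bA$ be the completion of $G$ with respect to the subgroups $A^n\ZZ^d$, and let $\bA_0$ be the closure of $\ZZ^d$ in $\bA$. Thus $\bA$ is the sum, over the primes $p$ dividing $\det A$, of the subspaces of $\QQ_p^d$ contracted by $A$. The group $G$ acts smoothly on $\RR^d$ by
\[
\gamma_g(x)=F^{-n}(F^nx+A^ng)\qquad(A^ng\in\ZZ^d),
\]
and $F^a\gamma_gF^{-a}=\gamma_{A^ag}$. Let $\hat M$ be the quotient of $\RR^d\times\bA$ by $(x,z)\sim(\gamma_gx,z+g)$. It carries the $\ZZ^k$-action
\[
T^a(x,z)=(F^ax,A^az)
\]
and an action of $\bA$ by translation of $z$. Choosing representatives with $z\in\bA_0$ gives a projection $\pi:\hat M\to\TT^d$ and a metric on each \emph{leaf} $\RR^d\times\{z\}$. In this way $\hat M$ is the inverse limit of $f$. The same construction for the linear maps gives a compact group $\hat X$, for which we use the same letters $T^a$ and $\pi$.

By \eqref{approx}, the function $H(x,g)=H_0(\gamma_g^{-1}x)+g$ extends continuously to $\RR^d\times\bA$. It satisfies
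\[
H(\gamma_gx,z+g)=H(x,z)+g,\qquad H(F^ax,A^az)=A^aH(x,z).
\]
For $z\in\bA_0$, the maps $H(\cdot,z)$ are uniformly H\"older and at uniformly bounded distance from the identity. So $\hat h(x,z)=(H(x,z),z)$ is a continuous equivariant surjection $\hat M\to\hat X$.

\subsection{Lyapunov classes and heights}

Both $\RR^d$ and $\bA$ split into Lyapunov subspaces for the matrices $A^a$. The corresponding functionals $\log|\lambda(a)|$ and $\log|\lambda(a)|_p$ are non-zero. A \emph{class} $\chi$ is a ray of non-zero linear functionals on $\RR^k$, identified with a fixed representative, and $\ker\chi$ is its \emph{wall}. Let $E^\chi\subset\RR^d$ and $\bA^\chi\subset\bA$ be the sums of the subspaces whose functionals lie in $\chi$. A superscript $\chi$ on a vector denotes its $E^\chi$-component.

\begin{lem}\label{other}
If $\psi\neq\chi$ and $z'\in\bA^\psi$, then $H^\chi(x,z+z')=H^\chi(x,z)$.
\end{lem}
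\begin{proof}
Take $a$ with $\psi(a)<0<\chi(a)$. Since $A^{na}z'\to0$, the image of the difference under $A^{na}$ stays bounded. But $A^a$ expands $E^\chi$.
\end{proof}

Let $\operatorname{ht}$ be the absolute logarithmic Weil height, and put
\[
\eta(a)=\min_\lambda\operatorname{ht}(\lambda(a)).
\]
The logarithmic embedding of a group of $S$-units has finite kernel and discrete image. So each $\operatorname{ht}\circ\lambda$ extends to a seminorm on $\RR^k$ whose kernel has codimension equal to the rank of $\lambda(\ZZ^k)$. Hence $\eta$ is continuous and homogeneous, and vanishes only on finitely many subspaces of codimension at least two. If $\eta(a)>0$, no eigenvalue of $A^a$ is a root of unity, so $T^a$ is mixing on $\hat X$.

\begin{lem}\label{spread}
Let $y:\hat X\to[0,1)^d$ be the lift of $\pi$, let $a\in\ZZ^k$, and put $\rho=e^{-\eta(a)}$. The Haar probability that $(y,y\circ T^{-a})$ lies within $\rho$ of a given affine hyperplane of $\RR^{2d}$ is at most $C\rho$. The constant is independent of $a$ and of the hyperplane.
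\end{lem}
\begin{proof}
The Fourier coefficient of the law of this pair at $(m,m')\neq0$ vanishes unless $m'=-(A^a)^{\top}m$. Suppose that this equality holds, and use a fixed algebraic basis triangularizing the transposed matrices. Then $\lambda(a)=-l(m')/l(m)$ for some $\lambda$ and some coordinate $l$. So $\eta(a)\leqslant\log(|m|+|m'|)+C$.

The law therefore agrees with Lebesgue measure on trigonometric polynomials of degree less than $c/\rho$. Testing against a Fej\'er kernel, we see that balls of radius $\rho$ have mass $O(\rho^{2d})$. The lemma follows by covering.
\end{proof}

\subsection{Stable manifolds}

Since $\ZZ^k$ is amenable, there is an ergodic $\ZZ^k$-invariant probability $\hat\mu$ on $\hat M$ such that $\hat h_*\hat\mu$ is Haar measure. Fix it. The derivative along the leaves has an Oseledets splitting whose exponents are linear functionals, some of which may be zero. Let $\cE^\chi(\hx)$ be the sum of the Oseledets spaces with functional in $\chi$.

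Call $a$ \emph{regular} if it lies in the kernel of no non-zero functional of this cocycle, of $\RR^d$, or of $\bA$. For regular $a\in\ZZ^k$ and $\hx=(x,z)$, let $W_a(\hx)\subset\RR^d$ be the Pesin stable manifold of $T^a$ in the leaf of $\hx$. The \emph{stable set} of $\hx$ is
\[
W_a(\hx)\times\Big(z+\bigoplus_{\chi(a)<0}\bA^\chi\Big).
\]

Pesin theory for diffeomorphisms applies through the following embedding. Write $a=b-c$ with $b,c\in\NN^k$. The points $x_j=\pi T^{ja}\hx$ satisfy $f^c(x_{j+1})=f^b(x_j)$, and they determine $\hx$ because $a$ is regular. Let $\iota$ be a smooth embedding of $\TT^d$ in a Euclidean space. For small $\e$, the map
\[
\hx\longmapsto\Big(x_0,\ \sum_{j\geqslant0}\e^j\iota(x_{-1-j}),\ \sum_{j\geqslant0}\e^j\iota(x_{1+j})\Big)
\]
is injective. It conjugates $T^a$ to
\[
(x,v,w)\longmapsto\big(x',\ \e v+\iota(x),\ \e^{-1}(w-\iota(x'))\big),
\]
where $x'$ is the solution of $f^c(x')=f^b(x)$ for which $\iota(x')$ is nearest to $w$. This is a $C^\infty$ diffeomorphism near the compact image of $\hat M$, which is all that the quoted proofs use. The $v$-directions are the most strongly contracted ones, and dividing a stable manifold by them gives $W_a$. We use the following facts, valid almost everywhere.

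\smallskip
\noindent\textbf{(P1) Strong stable manifolds} \cite{Ru,KK,BRW}. Local stable and strong stable manifolds of $T^a$ are equivariant under $\ZZ^k$, and their geometry is tempered along $\ZZ^k$-orbits. Consequently such a manifold lies locally in $W_{a'}$ for every regular $a'$ contracting its tangent space.

\smallskip
\noindent\textbf{(P2) Normal forms} \cite[Theorem 2.5]{KS}. Stable manifolds have global $C^\infty$ charts, depending measurably on the base point. In these charts the dynamics, and the changes of base point along a stable manifold, are sub-resonance polynomial maps composed with translations.

We use (P2) in the following form. Call some of the negative exponents of $T^a$ \emph{slow}, all of them closer to zero than the remaining negative exponents, and let $\sigma$ be their largest modulus. The strong stable manifolds of the remaining exponents foliate $W_a(\hx)$ by \emph{fast leaves}. Weight each coordinate by the modulus of its exponent. Let $\cP(\hx)$ be the space of polynomials in the slow coordinates of weighted degree at most $\sigma$, or the constants if no exponent is slow. Then:
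\begin{itemize}
\item $\cP(\hx)$ is a space of smooth functions on $W_a(\hx)$. It depends only on the stable set and is $T^a$-equivariant.
\item A basis of $\cP(\hx)$ is a submersion onto a closed connected submanifold of $\RR^D$, and its fibres are the fast leaves. The dimension $D$ depends only on the ratios and multiplicities of the slow exponents.
\item In suitable measurable bases, the induced cocycle $Q$ and its inverse are bounded. The exponents of $Q$ have modulus at most $\sigma$.
\end{itemize}
For the last item, take orthonormal bases for the quotient norm coming from jets of functions on the leaf $\RR^d\times\{z\}$, and filter $\cP(\hx)$ by the order of vanishing at $x$.

\smallskip
\noindent\textbf{(P3) Entropy} \cite[Corollary 5.3]{LY}. Let $\nu$ be ergodic for $T=T^a$. There is a measurable partition $\xi$, whose atoms are bounded neighbourhoods in stable sets, such that $T\xi\geqslant\xi$ and $\sH(T\xi\mid\xi)=\sh_\nu(T)<\infty$. Zero exponents are allowed.

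\smallskip
Here $\sH$ is Shannon entropy and $\sh$ is Kolmogorov--Sinai entropy. For a random variable $u$ we write $u_j=u\circ T^{-j}$ and $u_{[0,n)}=(u_0,\dots,u_{n-1})$. The following lemma is a variant of Pinsker's formula.

\begin{lem}\label{indep}
In the setting of {\rm(P3)}, let $\cZ$ be a $T$-invariant $\sigma$-algebra and let $u$ take finitely many values. Then
\[
\sH(u_{[0,n)}\mid\cZ)\leqslant\sH(u_{[0,n)}\mid\xi\vee\cZ)+o(n).
\]
\end{lem}
\begin{proof}
For a finite-valued $\cZ$-measurable $\zeta$,
\[
n\,\sh_\nu(T)-\sH(\zeta_{[0,n)})\leqslant\sH(T^n\xi\mid\xi\vee\zeta_{[0,n)})=\sum_{j<n}\sH(T\xi\mid\xi\vee\zeta_{[-j,n-j)}).
\]
Divide by $n$, apply martingale convergence, and let $\zeta$ increase to $\cZ$. This gives $\sH(T\xi\mid\xi\vee\cZ)\geqslant\sh_\nu(T\mid\cZ)$.

Number the atoms of $T\xi$ inside each atom of $\xi$ by decreasing conditional measure. This number $i$ satisfies $\int\log i\leqslant\sH(T\xi\mid\xi)$, so $\alpha=(i,u)$ has finite entropy. Also $T^n\xi\leqslant\xi\vee\alpha_{[0,n)}$. Hence
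\[
\sH(\alpha_{[0,n)}\mid\xi\vee\cZ)\geqslant n\,\sh_\nu(T\mid\cZ)\geqslant\sH(\alpha_{[0,n)}\mid\cZ)-o(n).
\]
So the mutual information of $\alpha_{[0,n)}$ and $\xi$ given $\cZ$ is $o(n)$. The same then holds for $u_{[0,n)}$.
\end{proof}

\section{The Lyapunov exponents are linear}\label{s3}

Fix a class $\chi$ with $E^\chi\neq0$. A point $a_0$ of its wall is \emph{generic} if $\eta(a_0)>0$ and $a_0$ lies on no other wall of the functionals above. We consider regular $a\in\ZZ^k$ with $\chi(a)<0$ whose direction is sufficiently close to that of a generic $a_0$, and call them \emph{adjacent} to the wall.

As the direction of $a$ tends to that of $a_0$, we have $|\chi(a)|=o(|a|)$. Meanwhile $\eta(a)$ and the negative exponents outside $\chi$ stay comparable to $|a|$. We declare the exponents in $\chi$ to be slow.

\begin{prop}\label{wall}
If $a$ is adjacent to the wall of $\chi$, then for almost every $\hx=(x,z)$ the map $H^\chi(\cdot,z):W_a(\hx)\to E^\chi$ is a $C^\infty$ submersion whose fibres are the fast leaves. Moreover, the Lyapunov functionals of $\hat\mu$ are those of the linear action on $\RR^d$, with the same multiplicities.
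\end{prop}

First note that $H^\chi$ is constant on fast leaves, throughout the stable set. Indeed, by equivariance and H\"older continuity, its values at two points of a fast leaf differ by $O(\|A^{-na}|_{E^\chi}\|e^{-c|a|n})$, which tends to zero.

Let $e:W_a(\hx)\to\RR^D$ be the chosen basis of $\cP(\hx)$. The number $D$ does not depend on $a$. Define the \emph{picture} at $\hx$ to be the closed set
\[
c(\hx)=\big\{\big(e(x'),\,z',\,H^\chi(x',z+z')-H^\chi(x,z)\big):\ x'\in W_a(\hx),\ z'\in\bA^\chi\big\}.
\]
The locally compact group $\cG=GL_D(\RR)\times\bA^\chi\times E^\chi$ acts on closed subsets of $\RR^D\times\bA^\chi\times E^\chi$, linearly in the first factor and by translations in the others. Let $\tau:\cG\to E^\chi$ be the projection, and let $\theta=\mathrm{Id}\times A^a\times A^a$. Equivariance gives
\begin{equation}\label{equiv}
c(T^a\hx)=Q(\hx)\,\theta\,c(\hx).
\end{equation}
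If $\hx'=(x',z')$ lies in the stable set of $\hx$, then (P2) and Lemma \ref{other} give
\begin{equation}\label{along}
c(\hx')=g\,c(\hx)\quad\text{for some }g\in\cG\text{ with }\tau(g)=H^\chi(x,z)-H^\chi(x',z').
\end{equation}

Let $\Sigma(\hx)$ be the stabilizer of $c(\hx)$ in $\cG$. Its identity component $\Sigma^0$ is a Lie subgroup of $GL_D(\RR)\times E^\chi$. So $V(\hx)=\tau(\Sigma^0)$ is a linear subspace. It depends only on the $\cG$-orbit of the picture, and $V(T^a\hx)=A^aV(\hx)$.

The elements of $\Sigma$ whose $\bA^\chi$-component lies in a fixed compact open subgroup form an open subgroup, which projects properly onto a Lie subgroup of $GL_D(\RR)\times E^\chi$. Hence $\tau$ maps some open subgroup of $\Sigma$ onto $V$. In particular, $\tau(\Sigma)$ is a countable union of cosets of $V$.

\begin{lem}\label{symmetry}
$V(\hx)=E^\chi$ almost everywhere.
\end{lem}
\begin{proof}
Assume the contrary. By a theorem of Kechris \cite{Ke}, every Borel action of a second countable locally compact group on a standard Borel space has a lacunary section. Thus there are a Borel set $\mathcal C$ meeting every $\cG$-orbit of closed sets, and a neighbourhood $U$ of the identity, such that $Uc\cap\mathcal C=\{c\}$ for all $c\in\mathcal C$. Each orbit meets $\mathcal C$ in a countable set.

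Choose a measurable $g(\hx)\in\cG$ with $c^*(\hx):=g(\hx)c(\hx)\in\mathcal C$, and put $t=\tau(g)$. After shrinking $U$, we find a set $\cM$ of positive measure on which $V\neq E^\chi$, the element $g$ stays in a compact set, and
\begin{equation}\label{small}
\tau\big(U\cap\operatorname{Stab}c^*(\hx)\big)\subset V(\hx).
\end{equation}

Let $N$ be large. Put $T=T^{Na}$, $\hx_j=T^{-j}\hx$, $\Theta=\theta^N$ and $B=A^{Na}|_{E^\chi}$. Let $Q_n$ denote the $n$-step cocycle of $Q$, and set
\[
\beta=\log^+\|Q_N\|+\log^+\|Q_N^{-1}\|+\log^+\|\Theta^{-1}\|.
\]
As $N\to\infty$, $\beta/N$ converges in $L^1$ to a function bounded by $C_1|\chi(a)|$, with $C_1$ independent of $a$. So there is a $T$-ergodic component $\nu$ of $\hat\mu$ with
\[
\nu(\cM)>0\qquad\text{and}\qquad\int\beta\,d\nu\leqslant2C_1N|\chi(a)|.
\]
It projects to Haar measure, since $T$ is ergodic on $\hat X$. We work with $\nu$ and the partition $\xi$ of (P3). Let $p(\hx)\neq0$ be the orthogonal projection of $E^\chi$ onto $V(\hx)^\perp$.

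For $\hx\in\cM$, let $r\geqslant1$ be the first index with $\hx_r\in\cM$. By \eqref{equiv},
\[
c^*(\hx_r)=\kappa(\hx)\,\Theta^{-r}c^*(\hx),\qquad
\kappa(\hx)=g(\hx_r)\,Q_{Nr}(\hx_r)^{-1}\,\Theta^{-r}g(\hx)^{-1}\Theta^{r}\in\cG.
\]
Partition $\cG$ into Borel cells $P$ with $PP^{-1}\subset U$, each containing a right translate of one fixed neighbourhood of the identity. On $\cM$ define
\[
\ell=(r,\text{ the cell of }\kappa),\qquad
\omega=p\big(t(\hx)-B^rt(\hx_r)\big)=-pB^r\tau(\kappa).
\]
Off $\cM$, let $\ell$ be a fixed symbol and let $\omega=0$. Let $\cZ$ be the $T$-invariant $\sigma$-algebra generated by $V$ and $\omega$.

\begin{claim}\label{cheap}
If $a$ is adjacent and $N$ is large, then $\sh(\cZ)\leqslant\sH(\ell)<N\eta(a)$.
\end{claim}
\begin{proof}[Proof of Claim \ref{cheap}]
Define the size of $(L,z,v)\in\cG$ to be $\log^+\|L\|+\log^+\|L^{-1}\|+\log^+|z|+\log^+|v|$. Comparing Haar volumes, at most $Ce^{C_2R}$ cells contain an element of size at most $R$, where $C_2$ depends only on $\cG$.

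Give a label the weight $w$ equal to $r$ plus the least size in its cell, and give the fixed symbol weight zero. Then $\sum e^{-(C_2+1)w}<\infty$, so $\sH(\ell)\leqslant(C_2+1)\int w\,d\nu+C$. The size of $\kappa(\hx)$ is at most $C+2\sum_{j=1}^r\beta(\hx_j)$. By Kac's formula,
\[
\sH(\ell)\leqslant4C_1(C_2+1)N|\chi(a)|+C,
\]
with $C$ independent of $N$. This gives the second inequality.

On $\cM$, the pair $(c^*(\hx),\ell(\hx))$ determines both $c^*(\hx_r)$ and $\omega(\hx)$. Indeed, two possible values $\kappa,\kappa'$ satisfy $\kappa'\kappa^{-1}\in U$. By lacunarity they give the same $c^*(\hx_r)$, and then $\tau(\kappa')-\tau(\kappa)\in V(\hx_r)$ by \eqref{small}.

Let $r_0\geqslant0$ be the first index with $\hx_{r_0}\in\cM$. By \eqref{along}, on each atom of $\xi$ the subspace $V$ is constant and the pair $(r_0,c^*(\hx_{r_0}))$ takes countably many values. This pair and $\ell_{[0,n)}$ determine $\omega_{[0,n)}$. So every finite-valued function $\zeta$ of $(V,\omega)$ satisfies
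\[
\sH(\zeta_{[0,n)}\mid\xi)\leqslant n\sH(\ell)+o(n).
\]
Here the countable variable costs $o(n)$, because finitely many of its values carry nearly all the mass and $\zeta$ is finite-valued. Lemma \ref{indep}, applied with the trivial $\sigma$-algebra, removes the conditioning on $\xi$. This gives the first inequality.
\end{proof}

Regard the function $y$ of Lemma \ref{spread} as a function on $\hat M$, through $\hat h$. The digit $\delta=y-A^{Na}y_1$ is bounded and has bounded denominators, so it takes finitely many values. We have
\[
b_n:=y^\chi-B^ny_n^\chi=\sum_{j<n}B^j\delta_j^\chi,\qquad y^\chi=\sum_{j\geqslant0}B^j\delta_j^\chi.
\]
Put $\rho=e^{-nN\eta(a)}$, and let $[v]$ be the cell of $v\in E^\chi$ in a grid of mesh $\rho$.

\begin{claim}\label{thin}
$\sH([pb_n]\mid\cZ)=o(n)$.
\end{claim}
\begin{proof}[Proof of Claim \ref{thin}]
Put $t^\sharp=B^{r_0}t(\hx_{r_0})$. Since $t$ is bounded on $\cM$ and $pB^j$ kills $V(\hx_j)$, telescoping gives $pt^\sharp=\sum_{j\geqslant0}pB^j\omega_j$. So $pt^\sharp$ is $\cZ$-measurable.

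Take two points of one atom of $\xi$ with the same $r_0$ and $c^*(\hx_{r_0})$. By \eqref{along}, their values of $y^\chi-t^\sharp$ differ by an element of $\tau(\Sigma(\hx))+G^\chi$, where $G^\chi$ is the projection of the countable group $G$. Hence $p(y^\chi-t^\sharp)$ takes countably many values on each atom. So the law of $py^\chi$ given $\xi\vee\cZ$ is atomic, and dominated convergence gives
\[
\sH([py^\chi]\mid\xi\vee\cZ)=o(n).
\]
Up to boundedly many choices, $[py^\chi]$ is determined by $p$ and $\delta_{[0,Cn)}$. Lemma \ref{indep} therefore gives $\sH([py^\chi]\mid\cZ)=o(n)$. By invariance the same holds for $[p_ny_n^\chi]$. Finally $pb_n=py^\chi-pB^np_ny_n^\chi$, and the norms $\|B^n\|$ are bounded.
\end{proof}

We now bound the same entropy from below. Let $\mathbb P$ be the law of $\delta_{[0,n)}$, and let $\mathbb P'$ be its law conditioned on an atom of $\cZ$. On this atom $p$ is a fixed non-zero projection. For that fixed $p$, Lemma \ref{spread} shows that each value of $[pb_n]$ has $\mathbb P$-probability at most $C\rho$. So its entropy under $\mathbb P'$ is at least
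\[
-\log(C\rho)-\mathrm{KL}(\mathbb P'\|\mathbb P).
\]
The average of this Kullback--Leibler divergence is the mutual information of $\delta_{[0,n)}$ and $\cZ$, which is at most $n\sh(\cZ)+o(n)$. Thus
\[
\sH([pb_n]\mid\cZ)\geqslant n\big(N\eta(a)-\sh(\cZ)\big)-o(n).
\]
This contradicts Claims \ref{cheap} and \ref{thin}, and proves Lemma \ref{symmetry}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{wall}]
Write $H^\chi(\cdot,z)=\psi\circ e$, where $\psi$ is continuous on the connected manifold $Y=e(W_a(\hx))$. The group $\Sigma^0$ acts smoothly on $Y$, and $\psi(g\cdot)=\psi+\tau(g)$. By Lemma \ref{symmetry}, every orbit fibres over $E^\chi$. Hence
\[
\dim\cE^\chi=\dim Y\geqslant\dim E^\chi.
\]
This holds for every class, and $\sum_\chi\dim E^\chi=d$. So equality holds for every class, and there are no other Oseledets spaces.

The orbits in $Y$ are therefore open, and $\Sigma^0$ is transitive. Thus $\psi$ is an equivariant map between homogeneous spaces of equal dimension. It is a smooth covering of $E^\chi$, hence a diffeomorphism.

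The derivative of $H^\chi$ at $x$ along $\cE^\chi$ is a measurable conjugacy between the derivative cocycle and the linear action on $E^\chi$. So their exponents agree.
\end{proof}

\section{The semi-conjugacy descends to the support}\label{s4}

Put $W^s=W_{\mathbf1}$ and $W^u=W_{-\mathbf1}$.

\begin{lem}\label{ac}
The measure $\hat\mu$ is $\bA$-invariant. Its conditional measures along $W^s$ and $W^u$ are equivalent to volume on the whole manifolds.
\end{lem}
\begin{proof}
Let $T=T^{\pm\mathbf1}$. The stable sets are $W^s\times\bA$ and $W^u$ respectively. Give them the product of volume with Haar measure in the first case, and volume in the second. Let $J$ be the Jacobian of $T^{-1}$ for this measure. By Proposition \ref{wall}, almost every ergodic component $\nu$ satisfies
\[
\int\log J\,d\nu=\log|\det A|_{E^u}|\leqslant\sh_\nu(T).
\]
The inequality holds because $\nu$ projects to Haar measure.

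This is the equality case of the Jensen argument in \cite[Section 6]{LY}; see \cite{Liu} for its version on stable manifolds of endomorphisms. That argument identifies the conditional measures as the reference measure multiplied by the positive density $\prod_{j\geqslant1}J(T^j\hx)/J(T^j\,\cdot)$. In the first case this density is constant along cosets of $\bA_0$. So $\hat\mu$ is $\bA_0$-invariant, and by $T$-invariance it is $\bA$-invariant.
\end{proof}

\begin{prop}\label{leaves}
For almost every $\hx=(x,z)$ and $*\in\{s,u\}$, the map $H(\cdot,z)$ is a $C^\infty$ diffeomorphism from $W^*(\hx)$ onto $H(x,z)+E^*$.
\end{prop}
\begin{proof}
Let $b=\pm\mathbf1$ be such that $W^*=W_b$. By uniform continuity, $H$ maps $W_b(\hx)$ into $H(x,z)+E^*$.

We repeatedly use the following \emph{globalization}. The maps $T^{nb}$ bring any compact subset of $W_b(\hx)$ arbitrarily close to the base point. By recurrence to Lusin sets, an equivariant local property which holds near $x$ therefore holds, almost surely, on all of $W_b(\hx)$. In particular, an equivariant map which is a local diffeomorphism at $x$ is almost surely a global one.

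For a set $I$ of classes with $\chi(b)<0$ and $E^\chi\ne0$, let
\[
N_I(\hx)=\Big\{x'\in W_b(\hx):\ H(x',z)-H(x,z)\in\bigoplus_{\chi\in I}E^\chi\Big\}.
\]
Call $I$ \emph{good} if almost every $N_I(\hx)$ is a connected smooth submanifold, tangent at $x$ to $\bigoplus_I\cE^\chi$, and the conditional measures along $N_I$ are equivalent to volume. The set of all such classes is good by Lemma \ref{ac}.

\begin{claim}\label{cut}
If $I$ is good and $b'$ is regular, then $\{\chi\in I:\chi(b')<0\}$ is good.
\end{claim}
\begin{proof}[Proof of Claim \ref{cut}]
Join the chambers of $b$ and $b'$ by a segment which meets walls only at generic points. We follow it, deleting each class as it becomes positive. We show inductively that the current set is good, and that its manifold $N$ lies locally in the stable manifold of the current chamber.

Suppose that a class $\chi$ with $E^\chi\neq0$ becomes positive at the next wall. Take $a$ in the current chamber, adjacent to this wall. By Proposition \ref{wall}, $H^\chi$ is smooth on $N$ near $x$. It is a submersion at $x$ if $\chi\in I$, and it is constant otherwise. Its level set is therefore a smooth submanifold near $x$, and hence everywhere by globalization. The coarea formula gives the statement on conditional measures.

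Locally this level set lies in the fast leaf. By (P1) it lies in the stable manifold of the next chamber. If no such class becomes positive at the wall, (P1) applies to $W_a$ itself.
\end{proof}

By the claim, the empty set and all singletons are good. So a typical point is the only point of $W_b(\hx)$ with its value of $H$. Also, by globalization, $H-H(x,z)$ is a diffeomorphism from $N_{\{\chi\}}(\hx)$ onto $E^\chi$. Let $\sigma^\chi_{\hx}$ be its inverse.

Apply (P2) to $b$, with all negative exponents declared slow. For $\varphi\in\cP(\hx)$,
\[
\varphi\circ\sigma^\chi_{\hx}=(\varphi\circ F^{-nb})\circ\sigma^\chi_{T^{nb}\hx}\circ A^{nb}.
\]
The coefficients of $\varphi\circ F^{-nb}$ in the basis at $T^{nb}\hx$ are $O(C^n)$. Using returns to a Lusin set, the derivatives of order $r$ of the left side are $O(C^n\|A^{nb}|_{E^\chi}\|^r)$. They therefore vanish for large $r$. So $\varphi\circ\sigma^\chi_{\hx}$ is a polynomial of bounded degree.

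Now move successively along the manifolds $N_{\{\chi\}}$. For almost every $w\in E^*$ we reach a typical point $\sigma(w)\in W_b(\hx)$ at which $H$ equals $H(x,z)+w$. This point is unique. So $\varphi\circ\sigma$ is almost everywhere a polynomial of bounded degree in each variable $w^\chi$ separately, and hence is almost everywhere a polynomial.

A basis of $\cP(\hx)$ embeds $W_b(\hx)$ as a closed submanifold. So $\sigma$ extends to a smooth map $E^*\to W_b(\hx)$ with $H(\sigma(w),z)=H(x,z)+w$. At almost every $w$, its derivative maps each $E^\chi$ isomorphically onto $\cE^\chi$. Thus $H$ is a local diffeomorphism on a non-empty open subset of $W_b(\hx)$. Globalization at a typical point of this subset ends the proof.
\end{proof}

\begin{lem}\label{isolated}
For almost every $(x,z)$, the point $x$ is isolated in its level set of $H(\cdot,z):\RR^d\to\RR^d$.
\end{lem}
\begin{proof}
Let $x'\neq x$ be close to $x$ with the same value. By Proposition \ref{leaves}, $x'\notin W^s(\hx)$. So its forward orbit under $T^{\mathbf1}$ leaves the Pesin charts, of sizes comparable to $e^{-\e n}$, at a time $n'$ which tends to infinity as $x'\to x$.

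Take a Lusin set, visited with positive frequency, on which $H$ is uniformly bi-Lipschitz along local unstable manifolds. The last visit $n<n'$ satisfies $n'-n=o(n')$. At time $n$ the two points are at distance at least $e^{-2\e n}$. The image of $x'$ is within $Ce^{-cn}$ of the local unstable manifold, with $c$ independent of $\e$.

If $\alpha$ is the H\"older exponent of $H$, the two values of $H$ at time $n$ differ by at least $C^{-1}e^{-2\e n}-Ce^{-c\alpha n}$. This is positive for small $\e$ and large $n$, a contradiction.
\end{proof}

The conditional measures of $\hat\mu$ on the fibres of $\hat h$ are therefore atomic. By ergodicity they have a constant finite number $q$ of atoms, all of the same mass.

\begin{prop}\label{descend}
There is a closed set $S\subset\TT^d$ with $\operatorname{supp}\hat\mu=\pi^{-1}S$, invariant under $f$, $f^{-1}$ and all $\gamma_g$. The map $H_0$ descends to a continuous map $h:S\to\TT^d$ satisfying
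\[
h\circ f_i=A_i\circ h\qquad\text{and}\qquad h\circ\gamma_g=h+g.
\]
\end{prop}
\begin{proof}
The assertions about $S$ follow from the $\bA$-invariance of $\hat\mu$. It remains to show that $H(x,z)$ does not depend on $z$ on the support. By Lemma \ref{other}, it suffices to treat a class $\chi$ for which both $E^\chi$ and $\bA^\chi$ are non-zero.

The wall of such a class is rational, because it is the kernel of a $p$-adic functional. So it contains some $b\in\ZZ^k$ with $\eta(b)>0$. The matrix $A^b$ preserves a compact open subgroup $\bA'\subset\bA^\chi$. Define a continuous map $\Delta:\hat M\to C(\bA',E^\chi)$ by
\[
\Delta_{\hx}(z')=H^\chi(x,z+z')-H^\chi(x,z).
\]
Then $\Delta_{T^b\hx}=A^b\circ\Delta_{\hx}\circ A^{-b}$. In particular, the values $\Delta_{\hx}(z')$ have bounded two-sided $A^b$-orbits. On the subspace of such vectors, $A^b$ is an isometry for a suitable norm.

Assign to a point of $\hat X$ the finite set of values of $\Delta$ at the $q$ atoms above it. This is a factor map from the mixing system $(\hat X,T^b)$ to an isometric system, so it is almost everywhere constant. Hence $\Delta$ takes finitely many values on $\operatorname{supp}\hat\mu$.

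By compactness, $\Delta$ is then invariant on the support under translation by a compact open subgroup $\bA''\subset\bA'$. The identity
\[
\Delta_{\hx}(z_1+z_2)=\Delta_{\hx}(z_1)+\Delta_{\hx+z_1}(z_2)
\]
shows that $\Delta_{\hx}$ is a continuous homomorphism from $\bA''$ to $E^\chi$, so it vanishes on $\bA''$. Every $z'\in\bA^\chi$ has $A^nz'\in\bA''$ for large $n$. Equivariance under $T^{\mathbf1}$ ends the proof.
\end{proof}

\section{Smoothness of the semi-conjugacy}\label{s5}

The measure $\mu=\pi_*\hat\mu$ has support $S$, and $\hat\mu$ is locally the product of $\mu$ with Haar measure. So for almost every $y\in\TT^d$, the conditional measure of $\mu$ on $h^{-1}(y)$ has a set $R(y)$ of $q$ atoms. The map $f$ sends $R(y)$ bijectively onto $R(Ay)$.

For $*\in\{s,u\}$, a \emph{$*$-section over $y$} is a $C^\infty$ map $\sigma:E^*\to S$ such that $h(\sigma(w))=y+w$ for all $w$, and $\sigma(w)\in R(y+w)$ for almost all $w$.

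Fix a typical $z$, and invert $H$ on the $q$ disjoint manifolds $W^*$ through the atoms over $y$. By Lemma \ref{ac} and Proposition \ref{leaves}, for almost every $y$ this gives $q$ \emph{standard} $*$-sections. Their values enumerate $R(y+w)$, both for $w=0$ and for almost every $w$.

A \emph{box} is a small product of open balls in $E^s$ and $E^u$, placed in $\TT^d$. It is a \emph{$\delta$-box} if its preimage under $h$ lies in $q$ disjoint open balls $B_i$ of diameter less than $\delta$, and $R(y)$ has exactly one point in each $B_i$ for almost every $y$ in the box.

\begin{lem}\label{box}
For every $\delta>0$, almost every point lies in a $\delta$-box.
\end{lem}
\begin{proof}
By Lemma \ref{isolated}, we can surround the points of $R(y)$ by small balls $B_i$ with disjoint closures and $y\notin h(S\cap\partial B_i)$. Take a box $U\ni y$ disjoint from these compact images.

A section cannot cross $\partial B_i$ above $U$. So the function $y'\mapsto\#(R(y')\cap B_i)$ is essentially constant along almost every stable and unstable plaque of $U$. By Fubini's theorem it is essentially constant on $U$. The constant is positive because $\mu(B_i\cap h^{-1}U)>0$. There are $q$ balls, so each constant is one. Since $S=\operatorname{supp}\mu$, it follows that $h^{-1}U\subset\bigcup B_i$.
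\end{proof}

Above a typical plaque in a $\delta$-box, every section agrees with a standard one. Indeed, it stays in one ball $B_i$ and almost everywhere equals the unique atom there.

Choose Euclidean norms for which $A|_{E^s}$ and $A^{-1}|_{E^u}$ have norm at most some $\vartheta<1$. Given $r\geqslant2$ and $\rho\leqslant1$, put
\[
\|\sigma\|=\rho^r\sup_{|w|\leqslant\rho}|D^r\sigma(w)|.
\]
Let $o(\sigma)$ be the diameter of the image of $\{|w|\leqslant\rho\}$ under a lift of $\sigma$. Since $H_0-\mathrm{Id}$ is bounded, all sections satisfy $o(\sigma)\leqslant o_0$ for one constant $o_0$.

The next lemma is Moser's composition estimate \cite{Mo}, with the dependence on the oscillation recorded.

\begin{lem}\label{moser}
Write $o=o(\sigma)$, and let $\Phi$ be $F$ or $F^{-1}$. Then for $1\leqslant j\leqslant r$ and $|w|\leqslant\rho$,
\[
\rho^j|D^j\sigma(w)|\leqslant C_r\,o^{1-j/r}(\|\sigma\|+o)^{j/r},
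\]
and
\[
\|\Phi\circ\sigma\|\leqslant\big(\|D\Phi\|_{C^0}+C_r(o+o^{r-1})\big)(\|\sigma\|+o).
\]
The constant $C_r$ does not depend on $\rho$.
\end{lem}
\begin{proof}
The first inequality is the Landau--Kolmogorov inequality on a ball. For the second, expand $D^r(\Phi\circ\sigma)$ by the chain rule. Apart from $D\Phi\cdot D^r\sigma$, each term is a bounded derivative of $\Phi$ applied to $i\geqslant2$ derivatives of $\sigma$ of total order $r$. By the first inequality, such a term contributes at most $C_ro^{i-1}(\|\sigma\|+o)$.
\end{proof}

\begin{prop}\label{unstable}
For every large $r$ there are $\rho$ and $C$ such that $\|\sigma\|\leqslant C$ for every $u$-section $\sigma$ over almost every point.
\end{prop}
\begin{proof}
Take $r$ with $\vartheta^r(\|DF\|_{C^0}+1)\leqslant\frac14$. Then take a small $\delta$ with $C_r(\delta+\delta^{r-1})\leqslant1$.

Let $y=y_0,y_1,y_2,\dots$ be a backward $A$-orbit. A $u$-section $\sigma_0$ over $y$ determines $u$-sections $\sigma_n$ over $y_n$ with
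\[
\sigma_{n-1}(w)=f\big(\sigma_n(A^{-1}w)\big).
\]
Indeed, by Proposition \ref{descend}, a point of $S$ has exactly one $f$-preimage above each $A$-preimage of its image under $h$. Lemma \ref{moser} gives
\begin{equation}\label{rec}
\|\sigma_{n-1}\|\leqslant\Lambda_n(\|\sigma_n\|+o_0).
\end{equation}
Here we may take $\Lambda_n=\frac14$ if $o(\sigma_n)\leqslant\delta$, and in every case we may take $\Lambda_n=\Lambda$ for a constant $\Lambda\geqslant1$ independent of $\rho$.

Choose $\e>0$ with $(4\Lambda)^\e\leqslant2$. Let $\mathcal O$ be the open set of points whose closed unstable $\rho$-plaque lies in a $\delta$-box. By Lemma \ref{box}, its complement has measure less than $\e/2$ when $\rho$ is small. If $y_n\in\mathcal O$, then $o(\sigma_n)\leqslant\delta$.

The finite groups $A^{-N}\ZZ^d/\ZZ^d$ increase to a dense subgroup, so their cosets equidistribute uniformly. Hence for some $N$, \emph{every} point has at most a proportion $\e/2$ of its $N$-th preimages outside $\mathcal O$.

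Choose the backward orbit at random, with uniform transitions. Along each residue class of $n$ modulo $N$, apart from its first term, the indicators of $y_n\notin\mathcal O$ are dominated by independent trials with probability $\e/2$. By the law of large numbers there is $C_0$, independent of $y$, such that with probability at least $\frac12$,
\[
\#\{1\leqslant j\leqslant n:\ y_j\notin\mathcal O\}\leqslant\e n+C_0\qquad\text{for all }n.
\]
Along such an orbit $\Lambda_1\cdots\Lambda_n\leqslant C2^{-n}$. So \eqref{rec} gives
\[
\|\sigma_0\|\leqslant Co_0+C2^{-n}\|\sigma_n\|.
\]

Over almost every point of $\mathcal O$, each $u$-section agrees on the $\rho$-plaque with a standard one. So there is a set of positive measure over which all $u$-sections have uniformly bounded norm. For almost every $y$, almost every backward orbit visits this set infinitely often. Letting $n\to\infty$ along these visits gives $\|\sigma_0\|\leqslant Co_0$.
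\end{proof}

\begin{lem}\label{finite}
Every fibre of $h:S\to\TT^d$ has at most $q$ points.
\end{lem}
\begin{proof}
By Proposition \ref{unstable} and Lemma \ref{moser}, typical $u$-sections are uniformly Lipschitz on their $\rho$-plaques.

Let $y_0$ be typical, with standard $s$-sections $\sigma^1,\dots,\sigma^q$. Take any $t\in E^s$ and any $x\in h^{-1}(y_0+t)$. Since $S=\operatorname{supp}\mu$, the point $x$ is a limit of atoms $x_n\in R(y_0+t_n+w_n)$, where $(t_n,w_n)\to(t,0)$ avoids any prescribed null subset of $E^s\times E^u$.

By Fubini's theorem we may assume that $x_n$ lies on a standard $u$-section over $y_0+t_n$, starting at one of the points $\sigma^j(t_n)$. Its distance from that point is at most $C|w_n|$. So $x=\sigma^j(t)$ for some $j$.

Thus the lemma holds at every point of almost every linear stable leaf. Such points are dense in every unstable plaque.

Suppose that some $y$ has $q+1$ preimages. Approximate each by atoms and apply the Arzel\`a--Ascoli theorem to the $u$-sections through these atoms. We obtain $q+1$ continuous right inverses of $h$ over the unstable plaque of $y$. Their values are distinct near $y$, which contradicts the density just proved.
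\end{proof}

\begin{prop}\label{stable}
Proposition \ref{unstable} also holds for $s$-sections.
\end{prop}
\begin{proof}
Choose $r$ and $\delta$ as before, with $F^{-1}$ in place of $F$. For small $\rho$, every $s$-section has $o(\sigma)\leqslant\delta$. Otherwise a Hausdorff limit would give a non-trivial continuum in a fibre of $h$, contrary to Lemma \ref{finite}.

Put $\sigma_n=f^n\circ\sigma\circ A^{-n}$, an $s$-section over $A^ny$. Then \eqref{rec} holds with $\Lambda_n=\frac14$ for every $n$. Almost every forward orbit returns to a set over which the norms of $s$-sections are bounded, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take a $\delta$-box $U$, and let $K(y)$ be the point of $R(y)$ in $B_1$. Along almost every stable or unstable plaque, $K$ agrees almost everywhere with a section.

By Propositions \ref{unstable} and \ref{stable} and Lemma \ref{moser}, all distributional derivatives of $K$ along $E^s$ are bounded, and so are all those along $E^u$. Let $\Delta_s$ and $\Delta_u$ be the Laplacians along these subspaces. For every $r$, the elliptic operator $\Delta_s^r+\Delta_u^r$ maps $K$ to a bounded function. So $K$ agrees almost everywhere with a $C^\infty$ map $U\to S$, again denoted by $K$, and $h\circ K=\mathrm{Id}$.

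At almost every point, $DK$ maps $E^s$ and $E^u$ isomorphically onto the stable and unstable Oseledets spaces, so it is invertible. Hence the set $O$ of interior points of $S$ near which $h$ is a $C^\infty$ diffeomorphism is not empty.

The set $O$ is open and invariant under all $\gamma_g$. So the function $y\mapsto\#(O\cap h^{-1}y)$ is lower semi-continuous and $G$-invariant. By Lemma \ref{finite} it is bounded. The set where it is maximal is open and invariant under the dense group $G$, so it is all of $\TT^d$.

Thus $h:O\to\TT^d$ is a finite covering. In particular $O$ is compact as well as open, and $O=S=\TT^d$. Now $h$ is a $C^\infty$ covering of the torus whose lift $H_0$ is at bounded distance from the identity. It is therefore a diffeomorphism homotopic to the identity, and it conjugates each $f_i$ to $A_i$. The reduction in Section \ref{s2} completes the proof.
\end{proof}

\section{Applications to centralizers}\label{s6}

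\begin{proof}[Proof of Corollary \ref{B}]
Let $g$ commute with $f$ and have linearization $B$. Then $B$ belongs to the number field $\QQ[A]$, and the joint eigenvalues come from the embeddings of this field. The element $AB$ is not a unit, since $|\det AB|\geqslant2$. So the pair is totally non-invertible.

If $A$ and $B$ are multiplicatively independent, there is no rank-one factor. Theorem \ref{A} then conjugates $f$ smoothly to an affine map, and a translation conjugates this map to $A$.

Otherwise $B^n=A^m$ for some $(n,m)\neq0$. Since $A$ has infinite order, we may take $n\geqslant1$. Comparing determinants gives $m\geqslant0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
If $g$ is smoothly conjugate to $B$, then it commutes with the corresponding conjugate of $x\mapsto2x$, whose linearization is $2\,\mathrm{Id}$.

Conversely, every eigenvalue $\lambda$ of $B$ is a unit and is not a root of unity. So $2$ and $\lambda$ are multiplicatively independent, and $2\lambda$ is not a unit. Theorem \ref{A} conjugates $g$ smoothly to an affine map with linear part $B$. Since $1$ is not an eigenvalue of $B$, a translation conjugates this map to $B$.
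\end{proof}

\end{document}
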